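\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newenvironment{pf}{\noindent{\em Proof\/:}}{\hfill$\square$\par\medbreak}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}[1]{{}^t\!{#1}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{A dimension-free volume bound for Seshadri constants of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
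\maketitle
\tableofcontents

\section{Introduction}

Let $(X,L)$ be a polarized complex abelian variety of dimension $g\ge2$. Its
Seshadri constant is
\[
   \eps(X,L)=\inf_{C}\ \frac{L\cdot C}{\mult_0C},
\]
where $C$ runs through the irreducible curves containing the origin. One has
$\eps(X,L)\ge1$ \cite{N} and $\eps(X,L)^g\le L^g$. The constant is largest
when $(X,L)$ is very general in its moduli space, and the problem is to decide
how close $\eps(X,L)^g$ then comes to the volume $L^g$.

In low dimensions the two need not be equal. For a very general principal
polarization, $\eps=4/3$ if $g=2$ \cite{St} and $\eps=12/7$ if $g=3$
\cite{BS}; surfaces of any type are treated in the appendix to \cite{B}. In
arbitrary dimension, Lazarsfeld \cite{L1} bounded $\eps$ from below by the
length of the shortest period. Together with the work of Buser and Sarnak
\cite{BuS}, extended to all types by Bauer \cite{B}, this gives
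\[
   \eps(X,L)^g\ \ge\ \frac{2}{4^g}\,L^g
\]
for $(X,L)$ very general. An exponential loss is inherent in that method: the
fraction of $L^g$ which it yields is the density of a lattice packing of
$\R^{2g}$, hence is less than $2^{-1.19g}$ for large $g$ \cite{KL}. The volume
bound is known to be attained in two neighbouring situations, namely on
complex tori without subvarieties (see \cite{EV}) and at a sufficiently large
number of very general points of a projective variety \cite{O,I}. Neither
covers a single point of an abelian variety.

We show that the loss is bounded independently of the dimension. For $(X,L)$
very general, of any dimension and any type,
\[
   \frac1{32}\,L^g\ \le\ \eps(X,L)^g\ \le\ L^g ,
\]
and $1/32$ may be replaced by $e^{-2}-o(1)$ as $g\to\infty$ (see
theorem~\ref{main} and corollary~\ref{volume}). For a principal polarization,
this determines the Seshadri constant up to an additive error: in every
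dimension it lies between $(g!)^{1/g}-5/3$ and $(g!)^{1/g}$ (see
corollary~\ref{principal}). We also obtain bounds of the same precision for
the multiplicities of divisors, for any number of very general points
(corollary~\ref{points}) and for the separation of jets
(corollary~\ref{jets}). We do not decide whether $\eps(X,L)^g=L^g$ for large
$g$.

As in the work of Ein, K\"uchle and Lazarsfeld \cite{EKL}, we differentiate a
very singular section until it no longer vanishes on a given curve. The
derivatives are taken in the moduli directions by means of the heat equation,
a device which goes back to Andreotti and Mayer \cite{AM}. The new point is
the use of minors of the matrix of heat operators. A minor of size $m$ lowers
the multiplicity at the origin by at most $2$ (proposition~\ref{minors}). For
$m$ close to $g$, a suitable minor lowers the multiplicity along a family of
curves by $m+1$ (proposition~\ref{descent}). The proof of this second fact
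uses Gao's Ax--Schanuel theorem \cite{G1}.

\section{Multiplicities of theta functions}

\subsection{The largest multiplicity}

Besides $\eps(X,L)$, we consider
\[
   \omega(X,L)=\sup\Big\{\frac{\mult_0F}{n}\,;\ n\ge1,\
   0\ne F\in H^0(X,L^n)\Big\}.
\]
This number is finite, since $\mult_0F\le nL\cdot H^{g-1}$ for $H$ very ample.

\begin{lem}\label{omega}
{\rm (i)} We have $\eps(X,L)\le (L^g)^{1/g}\le\omega(X,L)$.

{\rm (ii)} For every non-zero $F\in H^0(X,L^n)$ and every $x\in X$, we have
$\mult_xF\le n\,\omega(X,L)$.
\end{lem}
\begin{pf}
For the first inequality in (i), see \cite[\S5.1]{L2}. The second follows by
comparing $h^0(X,L^n)=n^gL^g/g!$ with the number $\binom{M+g-1}{g}$ of
conditions imposed by a point of multiplicity $M$.

For (ii), let $t_x$ be the translation by $x$ and write
$t_x^*L^n=L^n\otimes P$ with $P\in\Pic^0(X)$. For each $a\ge1$, the ample
bundle $L\otimes P^{-a}$ has a non-zero section. Its product with
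$(t_x^*F)^a$ is a section of $L^{an+1}$ of multiplicity at least $a\mult_xF$
at the origin. Now let $a$ go to infinity.
\end{pf}

\subsection{Families of theta functions}

Fix a type $(d_1,\ldots,d_g)$ and set $D=\diag(d_1,\ldots,d_g)$. Let $\h_g$
be the Siegel upper half-space, of dimension $N=g(g+1)/2$, and write
$\e(x)=e^{2\pi ix}$. For $\tau\in\h_g$, the torus
\[
   X_\tau=\C^g/(\tau\Z^g+D\Z^g)
\]
carries a line bundle $L_\tau$ of the given type, such that the sections of
$L_\tau^n$ are the entire functions satisfying
\begin{equation}\label{auto}
   F(z+Dq)=F(z),\qquad
   F(z+\tau q)=\e\big(-\tfrac n2\,\tp q\tau q-n\,\tp qz\big)F(z)
\end{equation}
for all $q\in\Z^g$. Every polarized abelian variety of this type arises in
this way \cite[chapter 8]{BL}. A basis of $H^0(X_\tau,L_\tau^n)$ is
\[
   \theta_c(\tau,z)=\sum_{\nu\in c+n\Z^g}
   \e\big(\tfrac1{2n}\,\tp\nu\tau\nu+\tp\nu z\big),
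   \qquad c\in D^{-1}\Z^g/n\Z^g .
\]

Let $\cF_n$ be the space of holomorphic functions on $\h_g\times\C^g$ which
satisfy (\ref{auto}) for every $\tau$. Its elements are the sums
$\sum a_c(\tau)\theta_c$ with holomorphic coefficients $a_c$, and
$\cF_n\cF_{n'}\subset\cF_{n+n'}$. For $F\in\cF_n$, we let $\ord_0F$ be the
order of vanishing of $F$ along $\h_g\times\{0\}$.

Choose a multiple $\ell\ge3$ of $d_g$. Let $S$ be the moduli space of
principally polarized abelian varieties with full level-$\ell$ structure, let
$\cA\to S$ be the universal family and let
\[
   u:\h_g\times\C^g\to\cA
\]
be its uniformization. The lattice $\tau\Z^g+D\Z^g$ contains
$\ell(\tau\Z^g+\Z^g)$, hence is preserved by monodromy. The $X_\tau$ are
therefore the fibres of an abelian scheme $\cX\to S$, which is a finite
\'etale cover of $\cA$.

\subsection{Very general period matrices}

Consider, in the relative Hilbert scheme of $\cX\to S$, the locus of integral
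curves through the origin. It is a countable union of irreducible locally
closed subvarieties $T_j$, on each of which the degree of the curve and its
multiplicity at the origin are constant. We call $\tau\in\h_g$ {\em very
general} if the following conditions hold:
\begin{itemize}
\item[(a)] the Mumford--Tate group of $X_\tau$ is $\mathrm{GSp}_{2g}$ (in
particular, $X_\tau$ is simple);
\item[(b)] for all $n$ and $M$, the matrix
$\big(\partial_z^\alpha\theta_c(\tau,0)\big)_{|\alpha|<M,\,c}$ has at $\tau$
the largest rank that it takes on $\h_g$;
\item[(c)] if the image of $\tau$ in $S$ lies in the image of $T_j$, then
$T_j$ dominates $S$.
\end{itemize}
These conditions are satisfied outside a countable union of proper closed
analytic subsets of $\h_g$.

\begin{lem}\label{sections}
The number $\omega(X_\tau,L_\tau)$ takes the same value $\omega$ at all very
general $\tau$. For every $\eta>0$, there exist $n\ge1$ and a non-zero
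$F\in\cF_n$ with $\ord_0F\ge n(\omega-\eta)$.
\end{lem}
\begin{pf}
Suppose that $\tau$ is very general and that $L_\tau^n$ has a non-zero section
of multiplicity at least $M$ at the origin. The matrix in (b) then has a
non-zero kernel at every point of $\h_g$, which gives the first assertion. By
Cramer's rule, it annihilates a vector $(a_c)$ of holomorphic functions on
$\h_g$, not all zero. Then $F=\sum a_c\theta_c$ satisfies $\ord_0F\ge M$.
\end{pf}

\begin{lem}\label{curves}
Let $\tau_0$ be very general and let $C\subset X_{\tau_0}$ be an irreducible
curve through the origin. Set $\delta=L_{\tau_0}\cdot C$ and $\mu=\mult_0C$.
There exists a connected locally closed submanifold $Z$ of $\h_g\times\C^g$,
of dimension $N+1$, with the following properties.
\begin{itemize}
\item[{\rm (i)}] The projection $Z\to\h_g$ is a submersion.
\item[{\rm (ii)}] Every non-empty fibre $Z_\tau$ maps into an irreducible
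curve $C_\tau\subset X_\tau$ with $L_\tau\cdot C_\tau=\delta$ and
$\mult_0C_\tau=\mu$.
\item[{\rm (iii)}] The set $u(Z)$ is contained in an algebraic subvariety $Y$
of $\cA$ of dimension $N+1$.
\end{itemize}
\end{lem}
\begin{pf}
By (c), the curve $C$ belongs to some $T_j$ which dominates $S$. Choose a
non-empty locally closed subvariety $S'\subset T_j$ which is \'etale over $S$.
The universal curve over $S'$ has dimension $N+1$; let $Y$ be the closure of
its image in $\cA$. Over a small open subset of $\h_g$, the map to $S$ lifts
to $S'$, and this gives a flat family of integral curves $C_\tau$. Take for
$Z$ a lift to $\h_g\times\C^g$ of a small connected open subset of the locus
where this family is smooth over its base.
\end{pf}

\section{Minors of the heat operator}

Let $V=\Sym(g,\C)\times\C^g$. This is a vector space of dimension $N+g$ which
contains $\h_g\times\C^g$ as an open subset. We write the elements of $V^*$ as
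pairs $\xi=(P,\varphi)$, with $P\in\Sym(g,\C)$ and $\varphi\in\C^g$, the
pairing being
\[
   \langle(P,\varphi),(\tau,z)\rangle=\Tr(P\tau)+\tp\varphi z .
\]
To such a pair we attach the symmetric matrix of size $g+1$
\[
   B(\xi)=\begin{pmatrix}P&\varphi\\ \tp\varphi&0\end{pmatrix}.
\]
If $I$ and $J$ are subsets of $\{1,\ldots,g\}$ with $m\ge1$ elements each, we
set
\[
   b_{IJ}(\xi)=\det\begin{pmatrix}P_{IJ}&\varphi_I\\
   \tp\varphi_J&0\end{pmatrix}.
\]
This is a form of degree $m+1$ on $V^*$.

\begin{lem}\label{border}
If $\varphi\ne0$ and $B(\xi)$ has rank at least $m+1$, then
$b_{IJ}(\xi)\ne0$ for some $I$ and $J$ with $m$ elements.
\end{lem}
\begin{pf}
Suppose that $\varphi_i\ne0$. The $i$-th row and the last row of $B(\xi)$ are
independent, so they belong to a set of $m+1$ independent rows. In the
submatrix formed by these rows, the last column is non-zero, so it belongs to
a set of $m+1$ independent columns.
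\end{pf}

Differential operators on $V$ with constant coefficients are identified with
polynomials on $V^*$. Under this identification,
\[
   \partial_i=\frac{\partial}{\partial z_i}\qquad\text{and}\qquad
   R_{ij}=\frac{1+\delta_{ij}}2\,\frac{\partial}{\partial\tau_{ij}}
\]
correspond to $\varphi_i$ and $P_{ij}$. For a given $n$, set
$\gamma=1/(4\pi\sqrt{-1}\,n)$ and consider the heat operators
\[
   H_{ij}=R_{ij}-\gamma\,\partial_i\partial_j .
\]
They commute with each other, so we may form the minors
\[
   \Delta_{IJ}=\det\,(H_{ij})_{i\in I,\,j\in J}.
\]
Determinants of this kind are familiar from the theory of Siegel modular forms
and of Jacobi forms (cf.\ \cite{Ma,CK}). We shall need the following three
properties.

\begin{pro}\label{minors}
Let $I$ and $J$ have $m$ elements.
\begin{itemize}
\item[{\rm (i)}] The operator $\Delta_{IJ}$ maps $\cF_n$ to itself.
\item[{\rm (ii)}] It has order $m+1$ and principal symbol $\gamma\,b_{IJ}$.
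\item[{\rm (iii)}] For $F\in\cF_n$, we have
$\ord_0(\Delta_{IJ}F)\ge\ord_0F-2$.
\end{itemize}
\end{pro}
\begin{pf}
Termwise differentiation gives $H_{ij}\theta_c=0$. Hence
$H_{ij}(\sum a_c\theta_c)=\sum(R_{ij}a_c)\theta_c$, which proves (i).

The matrix $(\partial_i\partial_j)$ has rank one. In the expansion of
$\Delta_{IJ}$, all terms of degree at least two in $\gamma$ therefore cancel,
and
\[
   \Delta_{IJ}=\det R_{IJ}+\gamma\,
   \det\begin{pmatrix}R_{IJ}&\partial_I\\ \tp\partial_J&0\end{pmatrix}.
\]
This proves (ii). Each monomial on the right contains at most two derivatives
with respect to $z$, and the $R_{ij}$ do not decrease the order along
$\h_g\times\{0\}$. This proves (iii).
\end{pf}

\section{Conormal spaces to a family of curves}

From now on, $r$ denotes the largest integer with $r(r+1)/2\le g-2$, and
\[
   m=g-r .
\]
Thus $r<\sqrt{2g}$ and $m\ge2$. In this section, $Z$ and $Y$ are as in
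lemma~\ref{curves}. Both have codimension $g-1$.

\subsection{Intersections with affine subspaces}

We use the Ax--Schanuel theorem for the universal abelian variety in the
following form. It is a special case of \cite[theorem 1.1]{G1}.

\begin{thm}[Gao]\label{AS}
Let $Y$ be a closed algebraic subvariety of $\cA$, let $E$ be an affine
subspace of $V$ and let $W$ be an irreducible component of the analytic set
$E\cap u^{-1}(Y)$. If $u(W)$ is not contained in a proper weakly special
subvariety of $\cA$, then
\[
   \dim W\le\dim E+\dim Y-\dim\cA .
\]
\end{thm}

The weakly special subvarieties, called bi-algebraic in \cite{G1}, are
described in \cite[proposition 1.1]{G2}. Such a subvariety lies over a weakly
special subvariety $S_0$ of $S$. After a finite cover of $S_0$, it is the
translate of an abelian subscheme by a torsion section and by a constant
section of the isotrivial part.

Suppose that $\dim S_0>0$ and that $S_0$ contains a point with Mumford--Tate
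group $\mathrm{GSp}_{2g}$. Then $S_0$ is the image of an orbit of a normal
subgroup of $\mathrm{Sp}_{2g}$ (see \cite{Mo}), so that $S_0=S$. The geometric
generic fibre of $\cA\to S$ is simple and not isotrivial. The only weakly
special subvarieties over $S$ are therefore $\cA$ and the torsion
multisections.

Call a point $y=(\tau,z)$ of $Z$ {\em good} if $\tau$ is very general and $z$
is not a torsion point of $X_\tau$. The other points of $Z$ lie in a countable
union of proper closed analytic subsets. In particular, good points are dense
in $Z$.

\begin{lem}\label{affine}
Let $E$ be an affine subspace of $V$, and let $W$ be a connected submanifold
of $Z$ of positive dimension which is contained in $E$ and passes through a
good point. Then
\[
   \dim W\le\dim E-(g-1).
\]
\end{lem}
\begin{pf}
If the projection $W\to\h_g$ is not constant, the discussion above shows that
$u(W)$ lies in no proper weakly special subvariety. We apply theorem~\ref{AS}
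to a component of $E\cap u^{-1}(Y)$ which contains $W$.

Otherwise, $W$ is an open subset of a fibre $Z_\tau$, with $\tau$ very
general. Since $X_\tau$ is simple, it is generated by $C_\tau$, so no non-zero
linear form on $\C^g$ is constant on $W$. Hence $E$ contains
$\{\tau\}\times\C^g$, and $\dim E\ge g=\dim W+g-1$.
\end{pf}

\subsection{The rank of the bordered matrix}

For $y\in Z$, let $N^*_y\subset V^*$ be the annihilator of $T_yZ$. It has
dimension $g-1$. Since $Z\to\h_g$ is a submersion, every non-zero
$(P,\varphi)\in N^*_y$ has $\varphi\ne0$.

\begin{pro}\label{rank}
There is a dense open subset $Z^0$ of $Z$ such that, for every $y\in Z^0$ and
every non-zero $\xi\in N^*_y$, the matrix $B(\xi)$ has rank at least $m+1$.
\end{pro}
\begin{pf}
Consider the set
\[
   \Lambda=\{(y,\xi)\,;\ y\in Z,\ 0\ne\xi\in N^*_y,\
   \dim\ker B(\xi)\ge r+1\}.
\]
It is the cone over a closed analytic subset of the projectivized conormal
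bundle of $Z$. Its image in $Z$ is therefore closed and analytic. Since
$g+1-r=m+1$, it is enough to show that this image is not the whole of $Z$.

Assume the contrary. By Sard's theorem, some irreducible component of
$\Lambda$ has a smooth point at which the projection to $Z$ is a submersion.
This component is stable under $\C^*$, so its dimension is at least $N+2$.
Choose a non-empty connected open subset $\Sigma$ of its smooth locus on which
the projection to $Z$ is a submersion, the second projection
$\pi:\Sigma\to V^*$ has constant rank, and $\ker B(\xi)$ has constant
dimension $a\ge r+1$.

The image of $\Sigma$ in $Z$ is open, so there is a point $(y,\xi)\in\Sigma$
with $y$ good. After shrinking $\Sigma$ around this point, we may assume that
$\pi$ is a submersion with connected fibres onto a submanifold $\Pi$ of $V^*$.
Write $\pi^{-1}(\xi)=W\times\{\xi\}$, where $W$ is a submanifold of $Z$
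through $y$, and let $U\subset V$ be the annihilator of $T_\xi\Pi$. Then
\begin{equation}\label{dimW}
   \dim W=\dim\Sigma-(N+g-\dim U)\ \ge\ \dim U-(g-2).
\end{equation}

\smallskip
\noindent{\em The manifold $W$ is contained in $y+U$.\/}
The canonical $1$-form of $V\times V^*$ vanishes on the conormal bundle of
$Z$. Its differential therefore vanishes on $\Sigma$, that is,
\[
   \langle\xi_2,v_1\rangle=\langle\xi_1,v_2\rangle
\]
for any two vectors $(v_1,\xi_1)$ and $(v_2,\xi_2)$ tangent to $\Sigma$ at the
same point. At a point of $\pi^{-1}(\xi)$, take $v_1$ tangent to $W$ and
$\xi_1=0$. Since $\xi_2$ may be any vector of $T_\xi\Pi$, we get $v_1\in U$.
All tangent spaces of the connected manifold $W$ thus lie in $U$.

\smallskip
\noindent{\em The space $U$ has dimension at least $g-1$.\/}
Let $w=(x,\alpha)\in\C^g\times\C$ be in the kernel of $B(\xi)$. The rank of
$B$ is constant on $\Pi$, so $w$ extends locally to a holomorphic section of
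$\ker B$ over $\Pi$. Differentiate the equation $Bw=0$ in the direction
$\xi'=(P',\varphi')\in T_\xi\Pi$ and multiply on the left by $\tp w$. This
gives
\[
   0=\tp w\,B(\xi')\,w=\tp xP'x+2\alpha\,\tp\varphi'x
    =\langle\xi',(x\,\tp x,\,2\alpha x)\rangle .
\]
Hence $(x\,\tp x,2\alpha x)\in U$. Since $\varphi\ne0$, the map
$w\mapsto x$ is injective on $\ker B(\xi)$. The matrices $x\,\tp x$ therefore
span a space of dimension $a(a+1)/2$. By the definition of $r$,
\[
   \dim U\ge\frac{(r+1)(r+2)}2\ge g-1 .
\]

It now follows from (\ref{dimW}) that $\dim W>0$. Lemma~\ref{affine}, applied
to $E=y+U$, gives $\dim W\le\dim U-(g-1)$. This contradicts (\ref{dimW}).
\end{pf}

\subsection{Lowering the order along the family}

For a non-zero $F\in\cF_n$, let $\ord_ZF$ be the order of vanishing of $F$
along $Z$. It is the minimum, over $y\in Z$, of the multiplicity at $y$ of $F$
as a function of all $N+g$ variables. This minimum is attained on a dense open
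subset of $Z$. Set
\[
   s_0=(g-1)(m+1).
\]

\begin{pro}\label{descent}
Let $F\in\cF_n$ be non-zero, with $\ord_ZF\ge s_0$. Then there exist $I$ and
$J$ with $m$ elements such that $\Delta_{IJ}F\ne0$ and
\[
   \ord_Z(\Delta_{IJ}F)=\ord_ZF-(m+1).
\]
\end{pro}
\begin{pf}
Let $s=\ord_ZF$ and choose $y\in Z^0$ at which $F$ has multiplicity $s$. Let
$G$ be the term of degree $s$ in the Taylor expansion of $F$ at $y$. Since $F$
lies in the $s$-th power of the ideal of $Z$, the form $G$ is a non-zero
polynomial on $V/T_yZ$. The effect on $G$ of an operator with constant
coefficients therefore depends only on the restriction to $N^*_y$ of the
corresponding polynomial on $V^*$.

By proposition~\ref{rank} and lemma~\ref{border}, the forms $b_{IJ}$ have no
common zero on $N^*_y-\{0\}$. Hence $g-1$ general linear combinations of their
restrictions form a regular sequence. These have degree $m+1$, so the ideal
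they generate contains all forms on $N_y^*$ of degree greater than $(g-1)m$,
and in particular all forms of degree $s$. If all the operators $b_{IJ}$
annihilated $G$, then so would all derivatives of order $s$, which is absurd.

Choose $I$ and $J$ such that $b_{IJ}G\ne0$. By proposition~\ref{minors}~(ii),
the Taylor expansion of $\Delta_{IJ}F$ at $y$ begins with $\gamma\,b_{IJ}G$,
which has degree $s-m-1$. On the other hand, an operator of order $m+1$ lowers
the multiplicity at any point by at most $m+1$. This proves the proposition.
\end{pf}

\section{The Seshadri constant in the very general case}

\begin{pro}\label{key}
Let $Z$, $\delta$ and $\mu$ be as in lemma~\ref{curves}. For every non-zero
$F\in\cF_n$, we have
\[
   n\,\frac{\delta}{\mu}\ \ge\ \ord_0F-\frac2{m+1}\,\ord_ZF .
\]
\end{pro}
\begin{pf}
Denote the right-hand side by $M$. Apply proposition~\ref{descent} as long as
the order along $Z$ is at least $s_0$. The number of steps is at most
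$\ord_ZF/(m+1)$. By proposition~\ref{minors}, we end up with a non-zero
$F'\in\cF_n$ such that
\[
   s=\ord_ZF'<s_0\qquad\text{and}\qquad\ord_0F'\ge M .
\]

Let $y=(\tau,z)$ be a point of $Z$ at which $F'$ has multiplicity $s$. The
leading term of $F'$ at $y$ is a polynomial on $V/T_yZ$, and
$V=T_yZ+(\{0\}\times\C^g)$. Hence there is a multi-index $\alpha$ with
$|\alpha|=s$ and $\partial_z^\alpha F'(y)\ne0$.

The section $F'(\tau,\cdot)$ of $L_\tau^n$ has multiplicity at least $s$ at
all points of $Z_\tau$, hence at all points of the irreducible curve $C_\tau$.
Differentiating (\ref{auto}) by the Leibniz rule, we see that
$\partial_z^\alpha F'(\tau,\cdot)$ satisfies (\ref{auto}) on the preimage of
$C_\tau$ in $\C^g$. It therefore defines a section of $L_\tau^n|_{C_\tau}$,
which is not zero.

The function $\partial_z^\alpha F'(\tau,\cdot)$ has multiplicity at least
$M-s_0$ at the origin. On the normalization of $C_\tau$, the maximal ideal of
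the origin cuts out a divisor of degree $\mu$. Counting the zeroes of our
section, we get
\[
   n\delta\ge(M-s_0)\,\mu .
\]
The same argument applies to $F^a\in\cF_{an}$ for every $a\ge1$ and gives
$an\delta\ge(aM-s_0)\mu$. Divide by $a$ and let $a$ go to infinity.
\end{pf}

\begin{thm}\label{main}
Let $(X,L)$ be a very general polarized abelian variety of dimension $g\ge2$
and of arbitrary type. Let $r$ be the largest integer with
$r(r+1)/2\le g-2$, and let $m=g-r$. Then
\[
   \eps(X,L)\ \ge\ \frac{m-1}{m+1}\,\omega(X,L)\ \ge\
   \frac{m-1}{m+1}\,(L^g)^{1/g}.
\]
\end{thm}
\begin{pf}
Let $C\subset X$ be an irreducible curve through the origin, and let $Z$,
$\delta$ and $\mu$ be given by lemma~\ref{curves}. Let $\eta>0$, and let
$F\in\cF_n$ be given by lemma~\ref{sections}.

The image of $Z$ in $\h_g$ is open. It therefore contains a very general
$\tau$ for which $F(\tau,\cdot)$ is not identically zero. If $(\tau,z)\in Z$,
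lemma~\ref{omega}~(ii) gives
\[
   \ord_ZF\le\mult_zF(\tau,\cdot)\le n\omega .
\]
By proposition~\ref{key},
\[
   \frac{L\cdot C}{\mult_0C}=\frac\delta\mu\ \ge\
   \omega-\eta-\frac{2\omega}{m+1}.
\]
Since $\eta$ and $C$ are arbitrary, this proves the first inequality. The
second is lemma~\ref{omega}~(i).
\end{pf}

\begin{cor}\label{volume}
For $(X,L)$ very general, we have
\[
   \frac1{32}\,L^g\le\eps(X,L)^g\le L^g\le\omega(X,L)^g\le32\,L^g .
\]
As $g\to\infty$, the constant $32$ may be replaced by $e^2+o(1)$, uniformly in
the type.
\end{cor}
\begin{pf}
By theorem~\ref{main} and lemma~\ref{omega}, these inequalities hold with $32$
replaced by
\[
   K_g=\Big(\frac{m+1}{m-1}\Big)^g
      =\bigg(\Big(\frac{m+1}{m-1}\Big)^m\bigg)^{1+r/m}.
\]
We have $K_2=9$ and $K_3=27$. For every $g$, the inequality
$g\ge r(r+1)/2+2$ gives $2m-3r\ge(r-2)^2\ge0$, so that
\begin{equation}\label{rm}
   r/m\le2/3 .
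\end{equation}
The sequence $\big(\frac{m+1}{m-1}\big)^m$ decreases to $e^2$. For $g\ge4$ we
have $m\ge3$, hence $K_g\le8^{5/3}=32$. Finally, $r/m$ tends to $0$ as
$g\to\infty$, so $K_g$ tends to $e^2$.
\end{pf}

\begin{cor}\label{principal}
Let $(X,\Theta)$ be a very general principally polarized abelian variety of
dimension $g\ge2$. Then
\[
   (g!)^{1/g}-\frac53<\eps(X,\Theta)\le(g!)^{1/g}.
\]
Moreover, a divisor in $|n\Theta|$ has multiplicity at most
$n\big((g!)^{1/g}+4\big)$ at every point.
\end{cor}
\begin{pf}
Let $t=(g!)^{1/g}$, so that $2t\le g+1=m+r+1$. By theorem~\ref{main} and
(\ref{rm}),
\[
   t-\eps\le\frac{2t}{m+1}\le1+\frac r{m+1}<\frac53 .
\]
Since $\eps\le t$, the theorem also gives
$\omega-t\le2t/(m-1)\le1+(r+2)/(m-1)$. By (\ref{rm}), this is at most $4$ if
$m=2$ and at most $3$ if $m\ge3$. Now apply lemma~\ref{omega}~(ii).
\end{pf}

For a finite subset $\Gamma$ of $X$, let $\eps(X,L;\Gamma)$ be the infimum of
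$L\cdot C/\sum_{x\in\Gamma}\mult_xC$ over the irreducible curves $C$ which
meet $\Gamma$.

\begin{cor}\label{points}
Let $(X,L)$ be very general, let $k\ge1$ and let $\Gamma$ consist of $k$ very
general points of $X$. Then
\[
   \eps(X,L;\Gamma)\ge\frac{m-1}{m+1}\Big(\frac{L^g}{k}\Big)^{1/g}.
\]
In particular, $k\,\eps(X,L;\Gamma)^g\ge L^g/32$.
\end{cor}
\begin{pf}
By semicontinuity, it is enough to prove the inequality for one set of $k$
points. We may assume that $X=X_\tau$, where $k\tau$ is very general for the
type $(d_1,kd_2,\ldots,kd_g)$. Let $(X',L')$ be the variety of that type with
period matrix $k\tau$. The map $z\mapsto kz$ induces an isogeny $f:X\to X'$ of
degree $k$ with $f^*L'=L^k$; let $\Gamma$ be its kernel.

Let $C$ be an irreducible curve which meets $\Gamma$, and let $a$ be the
degree of $C\to C'=f(C)$. Then $kL\cdot C=aL'\cdot C'$. Since $f$ is \'etale,
we also have $\sum_{x\in\Gamma}\mult_xC=a\mult_0C'$. Hence
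$\eps(X,L;\Gamma)\ge\eps(X',L')/k$. As $(L')^g=k^{g-1}L^g$, the result follows
from theorem~\ref{main}.
\end{pf}

\begin{cor}\label{jets}
Let $s\ge0$, and fix a type with $g!\,d_1\cdots d_g>32\,(g+s)^g$. For all
$(X,L)$ in a dense Zariski open subset of the moduli space, $L$ separates
$s$-jets at every point of $X$. If $s\ge g^2$, the hypothesis is satisfied as
soon as
\[
   h^0(X,L)\ge53\binom{g+s}{g}.
\]
\end{cor}
\begin{pf}
The condition $\eps(X,L)>g+s$ expresses the ampleness of a line bundle on the
blow-up of $X$ at the origin, so it is Zariski open. By
corollary~\ref{volume}, it holds for very general $(X,L)$. The canonical
bundle of $X$ is trivial, and the Seshadri constant is the same at all points.
The first assertion therefore follows from Demailly's criterion
\cite[theorem 5.1.17]{L2}. For the second, note that
\[
   \frac{(g+s)^g}{g!}\le e^{g(g-1)/2s}\binom{g+s}{g}
\]
and that $32\,e^{1/2}<53$.
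\end{pf}

Of course, $s$-jets cannot be separated unless
$h^0(X,L)\ge\binom{g+s}{g}$.

\begin{rem}\normalfont
Equality can occur in proposition~\ref{key}. Let $g=2$, so that $m=2$, and let
$\Theta$ be a smooth symmetric theta divisor. Its image under multiplication
by $2$ is a curve in $|4\Theta|$ of multiplicity $6$ at the origin \cite{St}.
Take for $Z$ a piece of the family of these curves and for $F$ its equation.
Then $n=4$, $\delta=8$, $\mu=\ord_0F=6$ and $\ord_ZF=1$, and both sides are
equal to $16/3$. We do not claim that the constants in corollary~\ref{volume}
are optimal.
\end{rem}

\end{document}
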